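\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbb{I}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calN}{\mathcal{N}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inte}{int}

\title{Asymptotic Normality of Convex Hulls\\ under Log-Concave and Heavy-Tailed Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The convex hull of a random sample has Gaussian fluctuations under some distributions and not under others. We determine when normality holds for every $s$-concave distribution with $s>-\infty$, in every dimension $d\ge2$. This class contains all log-concave laws, as well as heavy-tailed ones such as the Student and Cauchy laws. We show that the face numbers and the rescaled probability content of the hull have variance of the order of the expected number of vertices, and we bound their distance to the normal law by a negative power of that number. They are asymptotically normal if and only if an explicit ratio of one-dimensional quantiles tends to zero. In particular, the central limit theorem holds uniformly over all log-concave distributions. The criterion fails at $s=-\infty$. The proof localizes the first and second order stability method that Austern and Zhou developed for cross-validation.
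\end{abstract}

\tableofcontents

\section{Introduction}

Let $X_1,\dots,X_n$ be independent observations from a distribution $\mu$ on $\RR^d$, and let $P_n$ be their convex hull. The hull can be regarded as a prediction rule, which announces that the next observation will fall in $P_n$. Its risk is the missed mass $1-\mu(P_n)$. An observation is mispredicted by the hull of the others exactly when it is a vertex. The leave-one-out estimate of the risk is therefore $f_0(P_n)/n$, where $f_k$ counts $k$-dimensional faces. We want to know for which $\mu$ such statistics are asymptotically normal.

The answer depends on the tails of $\mu$. For a Gaussian sample the face numbers obey a central limit theorem. For a Cauchy sample they remain bounded in probability. Normality of hull statistics is a long-standing conjecture \cite{Vu,BV}, but it has been established one family of distributions at a time, using the symmetry of the density or the regularity of its support.

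Austern and Zhou \cite{AZ} obtained central limit theorems for cross-validation from two properties of a learning rule. The effect of one observation must be small, and that effect must hardly depend on any second observation. Two things prevent a direct application to $P_n$. First, the hull is determined by rare observations, so averaged stability coefficients are too coarse. Second, an observation far in the tail, or near a sharp corner of the support, can destroy a large number of faces at once. Without regularity it is not even clear that the variance is of the order of the mean.

We resolve the question for Borell's $s$-concave measures with $s>-\infty$. Section~\ref{sec:main} contains a version of the stability method in which the coefficients depend on the location of the observations. It also contains the resulting variance bounds, the normal approximation, and a necessary and sufficient condition for normality. Section~\ref{sec:ex} treats log-concave and spherical models, and shows that the assumption $s>-\infty$ is needed. Proofs are in Section~\ref{sec:proofs}. The main estimate is a weighted Hilbert inequality, which controls the joint influence of two observations for all $s>-\infty$.

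\subsection{Related work}

For uniform samples, central limit theorems are due to Reitzner \cite{Re} and Vu \cite{Vu} in smooth bodies, to B\'ar\'any and Reitzner \cite{BR1} for Poisson samples in polytopes, and to Pardon \cite{Pa} in all planar bodies; see also \cite{Th}. A variance lower bound for all convex bodies is proved in \cite{BR2}. Uniform laws belong to our class, but our subject is the effect of a general density and its tails.

The closest result of that kind is the theorem of B\'ar\'any and Vu \cite{BV} for the Gaussian law. Besau and Th\"ale \cite{BT} treat continuous weights on smooth bodies. Pafis and Pandis \cite{PP} recently proved variance lower bounds for rotationally invariant log-concave laws. For power-law tails, boundedness of the number of vertices goes back to Carnal \cite{Ca}, and limit laws without normalization appear in \cite{KMTT}. We know of no central limit theorem for a general log-concave law, even in the plane, and of no criterion separating the two regimes without symmetry.

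Theorem~\ref{th:stab} follows the proof scheme of \cite[Theorem 3]{AZ}, which belongs to the approach to Stein's method initiated by Chatterjee \cite{Ch}. The idea of working with $2+\varepsilon$ moments is taken from Trauthwein's results for Poisson functionals \cite{Tr}. The use of Macbeath regions for random polytopes is due to B\'ar\'any and Larman \cite{BL}, and our variance lower bound adapts the local configurations of \cite{Re,BR2}. Hilbert-type operators on a convex set have been studied in harmonic analysis \cite{BP,Ba}, and we claim no novelty for the unweighted inequality on a single set.

\section{Main results}\label{sec:main}

\subsection{Notations and preliminaries}

Fix $d\ge2$. For $\alpha>0$, let $\calP_\alpha$ be the set of probability measures on $\RR^d$ with a density
\[
g^{-(d+\alpha)},\qquad g:\RR^d\to(0,\infty]\ \text{convex}.
\]
These are the absolutely continuous $s$-concave measures with $s=-1/\alpha$ \cite{Bo}. The class $\calP_\alpha$ grows as $\alpha$ decreases. Every log-concave density belongs to all of them, and the Student law with $\alpha$ degrees of freedom belongs to $\calP_\alpha$.

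We study the face numbers $f_0,\dots,f_{d-1}$ and the rescaled probability content $V(P)=n\mu(P)$. We call these the \emph{hull statistics}, and write
\[
\bar f_n=\EE f_0(P_n).
\]
For a unit vector $u$ and $t\in(0,1)$, let $q_u(t)$ be the number $r$ with $\mu\{x:u\cdot x\ge r\}=t$. The \emph{relative quantile gap} of $\mu$ is
\[
\delta_n=\inf_{|u|=1}\ \frac{q_u(1/n)-q_u(2/n)}{q_u(1/n)+q_{-u}(1/n)} .
\]
The numerator measures the spacing of the largest observations in direction $u$, and the denominator measures the range of the sample.

For a function $F$ of finite samples, its first and second order differences are
\[
\Delta_xF(\calY)=F(\calY\cup\{x\})-F(\calY),\qquad
\Delta_{x,x'}F(\calY)=\Delta_xF(\calY\cup\{x'\})-\Delta_xF(\calY).
\]
We write $\widehat W=(W-\EE W)/\sqrt{\Var W}$, and $d_W$ for the Wasserstein-1 distance.

\subsection{Main Results}

We begin with the stability theorem. Let $\nu$ be a measure of total mass $n\ge4$ on a Borel space, and let $Z_1,\dots,Z_n$ be i.i.d.\ with law $\nu/n$. A \emph{test sample} consists of at most two deterministic points together with i.i.d.\ points of law $\nu/n$. The conditions below are only required for $\nu$-almost all values of $x$, $x'$ and the deterministic points.

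\begin{theorem}\label{th:stab}
Let $p\in(2,3]$ and $N,\Lambda>0$. Suppose that there are nonnegative functions $G$ and $\Gamma$ such that:
\begin{itemize}
\item[$H_0$.] $F$ is symmetric, and $W=F(Z_1,\dots,Z_n)$ has variance $\sigma^2\in(0,\infty)$.
\item[$H_1$.] $\|\Delta_xF(\calY)\|_{4}\le G(x)$ for all test samples of size $n-1$.
\item[$H_2$.] $\|\Delta_{x,x'}F(\calY)\|_{4}\le \Gamma(x,x')G(x')$ for all test samples of size $n-2$.
\item[$H_3$.] $\int G^2d\nu\le N$ and $\int G^pd\nu\le N$. Moreover $\Gamma\le\Lambda$, and the operator with kernel $\Gamma$ has norm at most $\Lambda$ on $L^2(\nu)$.
\end{itemize}
Then $\sigma^2\le4N$ and, with a constant $C$ depending only on $\Lambda$,
\[
d_W\bigl(\widehat W,\calN(0,1)\bigr)\le C\Bigl(\frac{N^{1/2+1/p}}{\sigma^2}+\frac N{\sigma^p}\Bigr).
\]
\end{theorem}

\begin{remark}
The function $G$ need not be bounded, and $\Gamma$ need not have bounded row sums. One observation may thus interact with many others.
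\end{remark}

The next theorem shows that a single parameter governs the fluctuations of the hull.

\begin{theorem}\label{th:hull}
There are constants $n_0,C,\gamma>0$, depending only on $d$ and $\alpha$, such that for every $\mu\in\calP_\alpha$, every $n\ge n_0$ and every hull statistic $F$,
\[
C^{-1}\bar f_n\le\Var F(P_n)\le C\bar f_n,\qquad
d_W\bigl(\widehat{F(P_n)},\calN(0,1)\bigr)\le C\,\bar f_n^{\,-\gamma}.
\]
\end{theorem}

Whether this parameter diverges can be read from the one-dimensional marginals.

\begin{theorem}\label{th:iff}
For $\mu\in\calP_\alpha$ and $n\ge n_0$, with $C$ depending only on $d$ and $\alpha$,
\begin{equation}\label{eq:gap}
C^{-1}\log(1/\delta_n)\le \bar f_n\le C\delta_n^{-d}.
\end{equation}
If $\mu=\mu_n\in\calP_\alpha$ is allowed to vary with $n$, the following are equivalent:
\begin{itemize}
\item[(i)] $\widehat{F(P_n)}\to\calN(0,1)$ in distribution for some hull statistic $F$;
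\item[(ii)] the same holds for every hull statistic;
\item[(iii)] $\bar f_n\to\infty$;
\item[(iv)] $\delta_n\to0$.
\end{itemize}
\end{theorem}

\begin{remark}
We do not optimize $\gamma$, and better rates are known in the special cases cited above. The Lebesgue volume of $P_n$ is covered only when $\mu$ is uniform, in which case it is proportional to $V$.
\end{remark}

\section{Examples}\label{sec:ex}

\subsection{Example: log-concave distributions}

Here no further condition is needed.

\begin{prop}\label{pr:lc}
There are constants $n_0,C,\gamma>0$, depending only on $d$, such that for every log-concave density on $\RR^d$, every $n\ge n_0$ and every hull statistic $F$,
\[
\bar f_n\ge C^{-1}\log\log n,\qquad
d_W\bigl(\widehat{F(P_n)},\calN(0,1)\bigr)\le C(\log\log n)^{-\gamma}.
\]
\end{prop}

\subsection{Example: restricted supports and spherical hulls}

Heavy tails do not prevent normality unless they are present in all directions.

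\begin{prop}\label{pr:supp}
If $\mu\in\calP_\alpha$ is fixed and its support is not $\RR^d$, then every hull statistic is asymptotically normal.
\end{prop}

Consider uniform points in a closed spherically convex subset of a hemisphere of $S^d$, with nonempty interior. Central projection turns their law into a density proportional to $(1+|x|^2)^{-(d+1)/2}$ on a convex set, which is in $\calP_1$. Hence the face numbers and the volume of the spherical hull are asymptotically normal whenever the set is not the whole hemisphere. This includes the wedges of \cite{wedge}.

\subsection{Counter-examples and remarks on conditions}

For the Student law with $\alpha$ degrees of freedom, $q_u(t)$ is asymptotic to a multiple of $t^{-1/\alpha}$. Thus $\delta_n\to(1-2^{-1/\alpha})/2$ and normality fails. Proposition~\ref{pr:lc} therefore does not extend to any $\calP_\alpha$.

The case $s=-\infty$ corresponds to $\alpha=0$. There the criterion itself breaks down.

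\begin{prop}\label{pr:zero}
There are probability densities $g_n^{-d}$, with $g_n$ convex, for which $\bar f_n\to\infty$ and $\liminf_n\PP(f_0(P_n)=d+1)>0$. In particular $f_0(P_n)$ is not asymptotically normal.
\end{prop}

\section{Proofs}\label{sec:proofs}

\subsection{Preliminary propositions}

We write $|A|$ for Lebesgue measure, and $h_L$ and $L^\circ$ for the support function and the polar of $L$. We use the following standard facts.

\begin{itemize}
\item[(F1)] \emph{Stein's method} \cite{Ro}. We have $d_W(W,\calN(0,1))\le\sup_h|\EE[Wh(W)-h'(W)]|$, where $|h'|\le1$ and $h'$ is $2$-Lipschitz.

\item[(F2)] \emph{The von Bahr--Esseen inequality} \cite{vBE}. Martingale differences satisfy $\EE|\sum_j\xi_j|^q\le2\sum_j\EE|\xi_j|^q$ for $1\le q\le2$.

\item[(F3)] \emph{Borell's theorem} \cite{Bo}. For $\mu\in\calP_\alpha$ the map $r\mapsto\mu\{u\cdot x\ge r\}^{-1/\alpha}$ is convex. Hence $q_u(t)$ is a concave function of $t^{-1/\alpha}$. If $\mu$ is log-concave, it is a concave function of $\log(1/t)$.

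\item[(F4)] \emph{Convex bodies} \cite{Sch}. A convex body $L\subset\RR^k$ with centroid $0$ satisfies $L\subset-kL$. A symmetric convex body lies between an ellipsoid and its $\sqrt k$-fold dilate (John). If $0\in\inte L$, then $|L^\circ|\,|L\cap(-L)|\ge c_k>0$. The last bound follows from John's theorem, the inclusion $(L\cap(-L))^\circ\subset L^\circ-L^\circ$, and the Rogers--Shephard inequality.

\item[(F5)] \emph{The beneath--beyond theorem} \cite[Section 5.2]{Gr}. Let $\Pi$ be a simplicial $d$-polytope and $x$ a point in general position. A facet is \emph{visible} if its hyperplane separates $x$ from $\Pi$. Call \emph{horizon faces} the faces, including the empty one, of the ridges lying in exactly one visible facet. Adding $x$ creates the joins of $x$ with the horizon faces, and removes the other faces of visible facets. The region added to $\Pi$ is the union of the simplices $\conv(\Phi\cup\{x\})$ over visible facets $\Phi$, and these have disjoint interiors.
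\end{itemize}

The next lemma is proved by the contour rotation behind the Fej\'er--Riesz inequality.

\begin{lemma}\label{le:lap}
For a convex body $L\subset\RR^d$ and a real function $\varphi\in L^2(L)$,
\[
\int_{\RR^d}\Bigl(\int_L\varphi(\xi)e^{\theta\cdot\xi-h_L(\theta)}d\xi\Bigr)^2d\theta\le(2\pi)^d\int_L\varphi^2 .
\]
\end{lemma}

\begin{proof}
By Fatou's lemma we may take $\varphi\in C_c^\infty(\inte L)$. For a unit vector $u$ put
\[
E_u(\zeta)=\int\varphi(\xi)e^{-\zeta(h_L(u)-u\cdot\xi)}d\xi .
\]
This is an entire function. Integration by parts in the direction $u$ shows that it decays faster than any power on $\{\Re\zeta\ge0\}$. Apply Cauchy's theorem to $E_u(\zeta)^2\zeta^{d-1}$ in the first quadrant:
\[
\int_0^\infty E_u(r)^2r^{d-1}dr\le\int_0^\infty|E_u(ir)|^2r^{d-1}dr .
\]
Here $|E_u(ir)|=|\int\varphi(\xi)e^{iru\cdot\xi}d\xi|$. Integrate over $u$ and use Plancherel's theorem.
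\end{proof}

\subsection{Proof of theorem~\ref{th:stab}}

In this proof $\lesssim$ hides constants depending only on $\Lambda$. Let $\EE_i$ integrate over $Z_i$ alone, and put
\[
U_i=W-\EE_iW,\qquad \tilde U_i=\EE[U_i\mid Z_1,\dots,Z_i],\qquad T=\sum_i\tilde U_iU_i .
\]
The $\tilde U_i$ are the martingale differences of $W$, so $\EE T=\sum_i\EE\tilde U_i^2=\sigma^2$. Define
\[
\bar G=G+\frac1n\int G\,d\nu,\qquad \bar\Gamma(x,z)=\Gamma(x,z)+\frac1n\int\Gamma(x',z)\,\nu(dx').
\]
By the Jensen and H\"older inequalities, $\int\bar G^rd\nu\le2^rN$ for $r\in[2,p]$. The kernel $\bar\Gamma$ and its operator norm are at most $2\Lambda$. By $H_1$ we have $\EE[|U_i|^r\mid Z_i]\le\bar G(Z_i)^r$ for $1\le r\le4$. In particular $\sigma^2\le\sum_i\EE U_i^2\le4N$.

Let $h$ be as in (F1). The variable $\widehat W-U_i/\sigma$ does not depend on $Z_i$, and $\EE_i\tilde U_i=0$. Therefore
\[
\EE[\widehat Wh(\widehat W)]=\frac1\sigma\sum_i\EE\Bigl[\tilde U_i\bigl(h(\widehat W)-h(\widehat W-U_i/\sigma)\bigr)\Bigr].
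\]
Since $|h(w)-h(w-t)-th'(w)|\le\min(t^2,2|t|)\le2|t|^{p-1}$, we obtain
\begin{equation}\label{eq:stein}
d_W(\widehat W,\calN(0,1))\le\frac{\EE|T-\EE T|}{\sigma^2}+\frac2{\sigma^p}\sum_i\EE|U_i|^p .
\end{equation}
The sum is at most $8N$. Set $q=2p/(p+2)$, so that $1/q=1/2+1/p$ and $2<2q\le p$. It remains to prove that $\EE|T-\EE T|^q\lesssim N$.

Let $\nabla_j$ denote the change in a quantity when $Z_j$ is replaced by an independent copy $Z_j'$. By (F2) and Jensen's inequality,
\[
\EE|T-\EE T|^q\le2\sum_j\EE|\nabla_jT|^q .
\]
The diagonal terms satisfy $\sum_j\EE|\nabla_j(\tilde U_jU_j)|^q\lesssim\int\bar G^{2q}d\nu\lesssim N$.

Now fix $j$, and put $Y_i=|\nabla_j(\tilde U_iU_i)|$ for $i\ne j$. Condition on $Z_i,Z_j,Z_j'$ and on one further variable $Z_k$. By $H_1$ and $H_2$, the conditional $L^4$ norms satisfy
\[
\|U_i\|_4\le\bar G(Z_i),\qquad \|\nabla_jU_i\|_4\le\sum_{z\in\{Z_j,Z_j'\}}\bar\Gamma(Z_i,z)G(z).
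\]
The first bound also holds after $Z_j$ is replaced by $Z'_j$. The same bounds hold for $\tilde U_i$, because it is the average of $U_i$ over fresh copies of $Z_{i+1},\dots,Z_n$. Hence the conditional $L^2$ norm of $Y_i$ is at most $y(Z_i)$, where
\[
y(x)=2\bar G(x)\sum_{z\in\{Z_j,Z_j'\}}\bar\Gamma(x,z)G(z).
\]
We have $(\sum_iY_i)^q\le\sum_iY_i^q+\sum_iY_i(\sum_{k\ne i}Y_k)^{q-1}$. To the $i$th term of the last sum apply H\"older's inequality, conditionally on $Z_i,Z_j,Z_j'$, with exponents $1/(2-q)\le2$ and $1/(q-1)$. This gives
\[
\EE\Bigl[\Bigl(\sum_{i\ne j}Y_i\Bigr)^q\Bigm|Z_j,Z_j'\Bigr]\le\int y^qd\nu+\Bigl(\int y\,d\nu\Bigr)^q .
\]
Take expectations and sum over $j$. Writing $\bar\Gamma^*$ for the adjoint operator, the result is at most a constant times
\begin{align*}
&\iint\bar G(x)^q\,\bar\Gamma(x,z)\,G(z)^q\,\nu(dx)\nu(dz)+\int G^q\,(\bar\Gamma^*\bar G)^q\,d\nu\\
&\qquad\lesssim\|\bar G^q\|_{L^2(\nu)}\|G^q\|_{L^2(\nu)}+\bigl(\|G\|_{L^p(\nu)}\|\bar G\|_{L^2(\nu)}\bigr)^q\lesssim N .
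\end{align*}
Substituting in \eqref{eq:stein} completes the proof. \qed

\subsection{A lifted model and its local geometry}

From now on $\mu\in\calP_\alpha$, and we may assume $\alpha\le1$. Constants in $\lesssim$ and $\asymp$ depend only on $d$, $\alpha$ and any displayed subscript. We assume that $n$ exceeds such a constant.

Let $D=d+1$. For $z=(\xi,t)\in\RR^d\times\RR$ write $\tau(z)=t$ and $\pi z=\xi/t$. With $\kappa^{d+\alpha}=(d+\alpha)n$, define
\[
K=\overline{\{(tx,t):t>0,\ t\,g(x)\le\kappa\}},\qquad \nu(dz)=\tau(z)^{\alpha-1}\one(z\in K)\,dz .
\]
The set $K$ is convex, because the perspective of $g$ is convex. It has nonempty interior, lies in $\{\tau\ge0\}$, and has $0$ on its boundary. The change of variables $z=(tx,t)$ shows that $\pi$ maps $\nu$ to $n\mu$. Moreover $K$ is bounded, since otherwise it would contain a half-infinite cylinder, which has infinite mass.

We realize the sample as $X_i=\pi Z_i$, with $Z_i$ i.i.d.\ of law $\nu/n$. Hull statistics are regarded as functions of the lifted points.

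For $y\in\inte K$, let $\|\cdot\|_y$ be the norm with unit ball $B_y=(K-y)\cap(y-K)$. Put
\begin{gather*}
M^r(y)=\{x\in K:\|x-y\|_y\le r\},\qquad m(y)=|B_y|,\qquad w(y)=\tau(y)^{\alpha-1}m(y),\\
\lambda(dy)=\frac{dy}{m(y)}=\frac{\nu(dy)}{w(y)} .
\end{gather*}
For $r\le1$, $M^r(y)=y+rB_y$ is a Macbeath region. Since $\tau\ge0$ on $K$,
\begin{equation}\label{eq:tau}
|\tau(v)|\le\tau(y)\|v\|_y\qquad\text{for all }v\in\RR^D .
\end{equation}

\begin{lemma}\label{le:loc}
Let $r,t>0$ and $x,y\in\inte K$.
\begin{itemize}
\item[(a)] If $x\in M^r(y)$, then $\|\cdot\|_y\le(1+r)\|\cdot\|_x$. If also $r<1$, then $\|\cdot\|_x\le(1-r)^{-1}\|\cdot\|_y$ and $w(x)\asymp_rw(y)$. In particular $w$ is continuous.
\item[(b)] If $A\subset M^r(y)$ is Borel and $|A|=\theta m(y)$, then $\theta w(y)\lesssim_r\nu(A)\lesssim_r\theta^\alpha w(y)$. In particular $\nu(M^r(y))\asymp_rw(y)$.
\item[(c)] If $x\in M^r(y)$, then $w(x)\lesssim_rw(y)$.
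\item[(d)] For fixed $x$, $\lambda\{y:x\in M^r(y),\ w(y)\le t\}\lesssim_r(t/w(x))^{D/\alpha}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $v\in B_x$, then $y\pm v/(1+r)$ is a convex combination of $x\pm v$ and $y-(x-y)/r$, and these points are in $K$. If $r<1$ and $\|v\|_y\le1-r$, then $x\pm v\in y+B_y\subset K$. The claims on $w$ follow, using \eqref{eq:tau}.

(b) The lower bound holds because $\tau\le(1+r)\tau(y)$ on $M^r(y)$. For the upper bound, contract $M^r(y)$ by the factor $1-\eta$ towards a point where $\tau$ is largest. The image lies in $\{\tau\ge\eta\tau(y)\}$, so
\[
|M^r(y)\cap\{\tau<\eta\tau(y)\}|\le D\eta\,|M^r(y)|\lesssim_r\eta\,m(y).
\]
This is trivially true for $\eta\ge1$ as well. Summing over $\eta=2^{-k}\theta$, $k\ge0$, shows that the part of $A$ with $\tau<\theta\tau(y)$ has mass $\lesssim_r\theta^\alpha w(y)$. The rest has mass at most $\theta^\alpha w(y)$.

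(c) By (a), $M^1(x)\subset M^{2r+1}(y)$. Apply (b).

(d) Let $x\in M^r(y)$ and $R=m(y)/m(x)$, so that $R\gtrsim_r1$ by (a). The set $B_x+[0,y-x]$ lies in $(1+2r)B_y$. It contains at least $\|y-x\|_x/2$ translates of $B_x$ with disjoint interiors. Hence $\|y-x\|_x\lesssim_rR$, and \eqref{eq:tau} gives $\tau(y)\lesssim_rR\,\tau(x)$. It follows that $w(y)/w(x)\gtrsim_rR^\alpha$. The set in (d) therefore lies in $x+C_r(t/w(x))^{1/\alpha}B_x$, and $m(y)\gtrsim_rm(x)$ on it.
\end{proof}

A halfspace $\{u\cdot x\ge r\}$ of $\RR^d$ lifts to the \emph{cap} $C=K\cap\{\ell\ge0\}$, where $\ell(\xi,t)=u\cdot\xi-rt$. Every cap contains $0$, and contains $x/2$ whenever it contains $x$. Caps with the same $u$ are called parallel, and are nested. If $|C|>0$, let $y_C$ be the Lebesgue centroid of $C$, and define its \emph{core}
\[
R_C=\{y:\|y-y_C\|_{y_C}<1/(2D)\}.
\]
Set $a=1/(4D)$ and $b=2D$.

\begin{lemma}\label{le:cap}
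We have $C\subset M^D(y_C)$, $\lambda(R_C)\asymp1$ and $\nu(R_C)\asymp\nu(C)$. For every $y\in R_C$,
\[
M^a(y)\subset\{\ell>0\},\qquad C\subset M^b(y),\qquad w(y)\asymp\nu(C).
\]
\end{lemma}

\begin{proof}
By (F4), $C-y_C\subset-D(C-y_C)$. This gives $C\subset M^D(y_C)$ and $\max_K\ell-\ell(y_C)\le D\ell(y_C)$. Thus $|\ell(v)|\le D\ell(y_C)\|v\|_{y_C}$, and $\ell(z)>0$ whenever $\|z-y_C\|_{y_C}<1/D$. Lemma~\ref{le:loc}(a) transfers these inclusions to $y\in R_C$, and Lemma~\ref{le:loc}(b) gives the masses.
\end{proof}

Let $N$ be the largest number of caps of mass $1$ with pairwise disjoint cores. Fix such a family $C_1,\dots,C_N$. We will see that $N\asymp\bar f_n$. Let $\calS$ be the union of the cores of all caps of mass at least $1$. It is an open set, and every $y\in\calS$ satisfies $w(y)\gtrsim1$ and $0\in M^b(y)$.

\begin{lemma}\label{le:count}
For every $c>0$, $\int_{\calS}e^{-cw}d\nu\lesssim_cN$.
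\end{lemma}

\begin{proof}
Let $y\in R_C$ with $\nu(C)\ge1$, and let $C'\subset C$ be the parallel cap of mass $1$. By maximality, $R_{C'}$ meets some $R_{C_j}$ at a point $y'$. Then $y'\in M^b(y)$ and $y_{C_j}\in M^b(y')$. Hence $y_{C_j}\in M^{b(b+2)}(y)$. Lemma~\ref{le:loc}(d), applied to each of the $N$ centroids, gives
\[
\nu\{y\in\calS:w(y)\le t\}\lesssim Nt^{1+D/\alpha}.
\]
Sum over dyadic values of $t\gtrsim 1$.
\end{proof}

\subsection{A weighted Hilbert inequality}

\begin{prop}\label{pr:hil}
The kernel $1/w\bigl(\frac{x+y}4\bigr)$ defines an operator of norm $\lesssim1$ on $L^2(\nu)$.
\end{prop}

\begin{proof}
Write $x=(\xi,s)$, $y=(\eta,t)$ and $z=(x+y)/2=(\zeta,u)$. Let $K_s=\{\xi:(\xi,s)\in K\}$ denote the horizontal slices, and put $B'=(K_u-\zeta)\cap(\zeta-K_u)$.

Since $0\in K$, the body $B_{z/2}$ contains the points $\pm z/2$ and the set $\frac12B'\times\{0\}$. Hence $m(z/2)\gtrsim u|B'|$. By (F4),
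\[
\frac1{w(z/2)}\lesssim\frac{1}{u^\alpha|B'|}\lesssim u^{-\alpha}\,\bigl|\{\theta\in\RR^d:h_{K_u}(\theta)-\theta\cdot\zeta\le1\}\bigr| .
\]
Convexity of $K$ gives $h_{K_s}+h_{K_t}\le2h_{K_u}$. Therefore
\[
\frac1{w(z/2)}\lesssim(s+t)^{-\alpha}\int_{\RR^d}e^{\theta\cdot\xi-h_{K_s}(\theta)}\,e^{\theta\cdot\eta-h_{K_t}(\theta)}\,d\theta .
\]
Take $\varphi_1,\varphi_2\ge0$ in $L^2(\nu)$, and put $\psi_i(s)=s^{(\alpha-1)/2}\|\varphi_i(\cdot,s)\|_{L^2(K_s)}$. Then $\|\psi_i\|_{L^2(0,\infty)}=\|\varphi_i\|_{L^2(\nu)}$. The Cauchy--Schwarz inequality in $\theta$ and Lemma~\ref{le:lap}, applied to each slice, give
\[
\iint\frac{\varphi_1(x)\varphi_2(y)}{w((x+y)/4)}\,\nu(dx)\nu(dy)\lesssim\int_0^\infty\!\!\int_0^\infty\frac{(st)^{(\alpha-1)/2}}{(s+t)^\alpha}\,\psi_1(s)\psi_2(t)\,ds\,dt .
\]
The last kernel is symmetric and homogeneous of degree $-1$. Schur's test with the function $t^{-1/2}$ bounds its norm by
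\[
\int_0^\infty t^{\alpha/2-1}(1+t)^{-\alpha}dt,
\]
which is finite exactly because $\alpha>0$.
\end{proof}

For $r\ge1$ define
\[
H_r(y,x)=\frac{\one\bigl(0,x\in M^r(y)\bigr)}{w(y)} .
\]
Where this is nonzero, $(x+y)/4\in M^r(y)$ by convexity. By Lemma~\ref{le:loc}(c) and Proposition~\ref{pr:hil}, $H_r$ has norm $\lesssim_r1$ on $L^2(\nu)$.

This would suffice for the variance upper bound. For normality we need slightly more. We obtain it by summing the iterates of the operator, as in the Rubio de Francia algorithm for weighted inequalities.

\begin{lemma}\label{le:gain}
There is $\varepsilon\in(0,1]$, depending only on $d$ and $\alpha$, such that the kernel
\[
\bigl(w(y)/w(x)\bigr)^\varepsilon H_b(y,x)\,\one(x\in K/2)
\]
has norm $\lesssim1$ on $L^2(\nu)$.
\end{lemma}

\begin{proof}
Fix interior points $x,y$ with $x\in K/2$ and $0,x\in M^b(y)$. The segment $[x,y]$ has two properties.

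First, every $z\in[x,y]$ satisfies $0\in M^b(z)$. Indeed this condition means $z\in\frac b{b+1}K$, and it holds at both endpoints.

Second, if $z'$ lies between $x$ and $z$, then $z'\in M^b(z)$. Indeed both points $z\pm(z'-z)/b$ lie between $x$ and $y+(y-x)/b$, which are in $K$.

By Lemma~\ref{le:loc}(a) there is a constant $A\ge2$ such that $M^{1/2}(z)$ and $M^{1/2}(z')$ are disjoint whenever $w(z)\ge Aw(z')$. Let $J=\max(0,\lfloor\log_A(w(y)/w(x))\rfloor)$. By continuity, we can choose $z_1,\dots,z_J$ in this order along the segment from $y$ to $x$, with $w(z_j)=A^{-j}w(y)$. The sets $O_j=M^{1/2}(z_j)$ are disjoint, and $\lambda(O_j)\ge c_0\gtrsim1$. Put also $O_0=\{y\}$ and $O_{J+1}=\{x\}$.

If $i<j$, $p\in O_i$ and $p'\in O_j$, the two properties and Lemma~\ref{le:loc}(a) give
\[
\|p'-p\|_p\le2\Bigl(\frac12+b+\frac{1+b}2\Bigr)=3b+2,\qquad\|p\|_p\le2\Bigl(b+\frac12\Bigr).
\]
So $H=H_{3b+2}$ satisfies $H(p,p')=1/w(p)$. In the integral defining the iterated kernel $H^{k+1}$, keep only the chains that visit $k$ of the sets $O_1,\dots,O_J$ in increasing order. This gives
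\[
H^{k+1}(y,x)\ge\binom Jk\frac{c_0^k}{w(y)} .
\]
Choose a constant $\beta>0$ with $\beta\|H\|\le1/2$. The operator $\sum_{k\ge0}\beta^kH^{k+1}$ has norm at most $2\|H\|$, and its kernel at $(y,x)$ is at least $(1+\beta c_0)^J/w(y)$. The claim follows with $\varepsilon=\min(1,\log_A(1+\beta c_0))$.
\end{proof}

\subsection{Proof of theorem~\ref{th:hull}}

We check the conditions of Theorem~\ref{th:stab}, and then bound the variance from below. Throughout, $\calY$ consists of between $n/2$ and $n$ i.i.d.\ points of law $\nu/n$, together with at most $d+1$ deterministic points. We write $\Pi=\conv\pi\calY$. For almost every choice of the deterministic points, the projected points are almost surely in general position. A facet is called visible from $x$ when it is visible from $\pi x$.

\paragraph{First order stability.}
For a facet $\Phi$ of $\Pi$, let $C_\Phi$ be the cap beyond it. By (F5), $\Delta_xF(\calY)$ is determined by $x$ and the set of facets visible from $x$, and
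\[
|\Delta_xF(\calY)|\lesssim L(x):=\sum_{\Phi\text{ visible from }x}\bigl(1+\nu(C_\Phi)\bigr).
\]
Let $C_\Phi^+$ be the larger of $C_\Phi$ and the parallel cap of mass $1$. Let $\Phi$ be visible from $x$, and let $y$ be in the core of $C_\Phi^+$. Then $y\in\calS$, and Lemma~\ref{le:cap} shows the following:
\begin{itemize}
\item $M^b(y)$ contains $x/2$ and the $d$ lifted vertices of $\Phi$;
\item $1+\nu(C_\Phi)\lesssim w(y)$;
\item either $M^a(y)\cap\calY=\emptyset$, or $w(y)$ is at most a constant $c_1$.
\end{itemize}
Each core has $\lambda$-measure $\asymp1$, and a facet is determined by its vertices. Hence
\[
L(x)\lesssim\int_\calS\one\bigl(x/2\in M^b(y)\bigr)\,\chi(y)\,\lambda(dy),
\]
where
\[
\chi(y)=w(y)\,\#\bigl(\calY\cap M^b(y)\bigr)^d\,\one\bigl(w(y)\le c_1\text{ or }\calY\cap M^a(y)=\emptyset\bigr).
\]
The number of random points in $M^b(y)$ is binomial with mean $\lesssim w(y)$. The set $M^a(y)$ is empty with probability at most $e^{-\nu(M^a(y))/2}$. By the Cauchy--Schwarz inequality, $\|\chi(y)\|_8\lesssim e^{-cw(y)}$ for a constant $c>0$. Put $\psi=\one_\calS\, e^{-cw}$. Minkowski's inequality now gives
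\begin{equation}\label{eq:first}
\|\Delta_xF(\calY)\|_8\lesssim\|L(x)\|_8\lesssim G(x):=\int H_b(y,x/2)\,\psi(y)\,\nu(dy).
\end{equation}

\paragraph{Integrability of $G$.}
The substitution $x\mapsto x/2$ changes $\nu$ by a constant factor. Lemmas~\ref{le:loc}(b) and \ref{le:count} give $\int G\,d\nu\lesssim N$. The boundedness of $H_b$ gives $\int G^2d\nu\lesssim\int\psi^2d\nu\lesssim N$. Since $w\gtrsim1$ on $\calS$, Lemma~\ref{le:gain} gives
\[
\int G(x)^2\,w(x/2)^{-2\varepsilon}\,\nu(dx)\lesssim\int\psi^2w^{-2\varepsilon}d\nu\lesssim N .
\]
Finally, summing Lemma~\ref{le:loc}(d) over dyadic values of $t$ yields
\begin{equation}\label{eq:point}
G(x)\lesssim w(x/2)^{-D/\alpha}.
\end{equation}
The last two displays show that $\int G^pd\nu\lesssim N$ for $p=2+2\varepsilon\alpha/D\in(2,3]$.

\paragraph{Second order stability.}
Let $z=(x+x')/4$, and suppose that $z\in\inte\conv\calY$. Then the segment $[\pi x,\pi x']$ meets $\inte\Pi$. So no closed halfspace avoiding $\inte\Pi$ contains both of its endpoints.

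It follows that no facet of $\Pi$ is visible from both points. It also follows that no facet of $\conv(\Pi\cup\{\pi x'\})$ containing $\pi x'$ is visible from $x$. Adding $x'$ therefore leaves the set of facets visible from $x$ unchanged, and $\Delta_{x,x'}F(\calY)=0$.

By (F4), $M^1(z)$ contains a parallelepiped centered at $z$ of volume $\gtrsim m(z)$. Each of its $2^D$ open orthants has mass $\gtrsim w(z)$. If every orthant contains a point of $\calY$, then $z\in\inte\conv\calY$. Thus
\[
\PP\bigl(\Delta_{x,x'}F(\calY)\ne0\bigr)\le2^De^{-c'w(z)}
\]
for a constant $c'>0$. For a test sample $\calY$, we have $\Delta_{x,x'}F(\calY)=\Delta_{x'}F(\calY\cup\{x\})-\Delta_{x'}F(\calY)$, and \eqref{eq:first} applies to both terms. H\"older's inequality gives
\[
\|\Delta_{x,x'}F(\calY)\|_4\lesssim\Gamma(x,x')G(x'),\qquad\Gamma(x,x')=e^{-c'w((x+x')/4)/8}.
\]
This kernel is at most $1$, and is $\lesssim1/w((x+x')/4)$. By Proposition~\ref{pr:hil} it has norm $\lesssim1$. So $H_1$--$H_3$ hold, with $G$ and $N$ multiplied by constants.

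\paragraph{The mean.}
By symmetry, $\bar f_n=\int\PP(\pi x\notin P_{n-1})\,\nu(dx)$. The integrand is at most $\EE L(x)\lesssim G(x)$. On each core $R_{C_j}$ it is at least $(1-1/n)^{n-1}\ge1/e$. The same upper bound applies with $P_n$ in place of $P_{n-1}$. Hence
\begin{equation}\label{eq:mean}
\bar f_n\asymp N,\qquad\EE\bigl[n-V(P_n)\bigr]\lesssim N .
\end{equation}

\paragraph{The variance lower bound.}
Let $W=F(P_n)$, $r=d+2$ and $\varphi(Z_1,\dots,Z_r)=\EE[W\mid Z_1,\dots,Z_r]-\EE W$. Hoeffding's decomposition provides kernels $\varphi_k$ such that
\[
\varphi(z_1,\dots,z_r)=\sum_{\emptyset\ne I\subset\{1,\dots,r\}}\varphi_{\#I}(z_I),\qquad
\Var W=\sum_k\binom nk n^{-k}\int\varphi_k^2\,d\nu^k .
\]
We have $\binom nkn^{-k}\ge k^{-k}$. The cores $R_{C_j}$ are disjoint and have mass at most $1$. Therefore
\begin{equation}\label{eq:hoef}
\sum_{j\le N}\int_{(R_{C_j})^r}\varphi^2d\nu^r\lesssim\Var W .
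\end{equation}
We show that each term on the left is $\gtrsim1$.

Fix $C=C_j$ and write $y=y_C$, so that $w(y)\asymp1$. Let $\ell$ define the parallel cap with $\ell(y)=0$, which is contained in $C$. Normalize $\ell$ so that $\max_{B_y}\ell=\ell(e)=1$, with $e\in B_y$.

For $z\in K$ put $s=\max(0,-\ell(z))$. The point $(z+s(y+e))/(1+s)$ lies in $K\cap\{\ell\ge0\}\subset M^D(y)$. Hence $\|z-y\|_y\le D+(D+1)s$. Since $\|y\|_y\le D$, this implies, for linear $\ell'$,
\begin{equation}\label{eq:conf}
\max_{B_y}|\ell'-\ell|\le\frac1{2(D+1)}\quad\Longrightarrow\quad K\cap\{\ell'\ge0\}\subset M^{3D}(y).
\end{equation}

Use (F4) to choose a Euclidean norm on $\RR^D$ with $|v|\le\|v\|_y\le\sqrt D|v|$. Then $|y|\asymp1$, because $1\le\|y\|_y\le D$. Let $e_1,\dots,e_d$ be unit vectors forming a centered regular simplex in $\ker\ell\cap y^\perp$. Let $e_0$ be the unit normal to $\ker\ell$ with $\ell(e_0)<0$. Consider points $z_0,\dots,z_d$ with
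\begin{equation}\label{eq:config}
\bigl\|z_i-y-e_i/(8D^{3/2})\bigr\|_y\le\eta .
\end{equation}
If $\eta$ is a small enough constant, they lie in $R_C$ and form a basis of $\RR^D$. The coordinates $t_0,\dots,t_d$ in this basis satisfy $\max_i|t_i(v)|\asymp\|v\|_y$. Moreover $-t_0$, multiplied by a positive factor $\asymp1$, is within $O(\eta)$ of $\ell$ on $B_y$.

For small $\rho>0$ define
\[
I^\pm=\bigl\{x:\ \pm t_0(x)\in[\rho,2\rho],\ \ |t_i(x)-1/d|\le\rho\ \text{ for }1\le i\le d\bigr\}.
\]
Both sets lie in $R_C$ and have mass $\gtrsim\rho^D$. Let $\calY$ consist of $z_0,\dots,z_d$ and $n-d-2$ random points. If $x\in I^+$, then $\pi x$ is in the hull of $\pi z_0,\dots,\pi z_d$, so $\Delta_xF(\calY)=0$.

Now let $x\in I^-$. A facet visible from $x$ has a linear form $\ell'$ with $\ell'(z_i)\le0$ for all $i$ and $\ell'(x)>0$. After scaling,
\[
\ell'=-t_0-\sum_{i\ge1}\gamma_it_i,\qquad\gamma_i\ge0,\quad\sum_i\gamma_i\le4d\rho .
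\]
For small $\eta$ and $\rho$, \eqref{eq:conf} shows that the cap of every such form, including $-t_0$, lies in $M^{3D}(y)$. Also $\ell'(z_0)=-1$. So a visible facet other than $\Phi=\conv(\pi z_1,\dots,\pi z_d)$ must have a random lifted vertex in the slab
\[
S=\{z\in M^{3D}(y):|t_0(z)|\le c_2\rho\},
\]
where $c_2$ is a constant. By Lemma~\ref{le:loc}(b), $\nu(S)\lesssim\rho^\alpha$. Let $\mathcal B$ be the event that a random point falls in $S$. Let $\mathcal G$ be the event that none falls in $M^{3D}(y)$. Then $\PP(\mathcal B)\lesssim\rho^\alpha$ and $\PP(\mathcal G)\gtrsim1$.

On $\mathcal G$, $\Phi$ is a facet and is the only visible one. In that case $\Delta_xf_k=\binom dk-\one(k=d-1)\ge1$, and
\[
\Delta_xV\ge\nu\bigl(\conv(0,z_1,\dots,z_d,x)\bigr)\gtrsim\rho .
\]
As $\Delta_xV\ge0$ always, we get $\EE\Delta_xV\gtrsim\rho$.

Outside $\mathcal B$, no facet other than $\Phi$ is visible, so $\Delta_xf_k\ge0$. Since $B_{x/2}\supset B_x/2$, we have $w(x/2)\gtrsim w(x)\gtrsim1$. Then \eqref{eq:first} and \eqref{eq:point} give $\|\Delta_xf_k\|_2\lesssim1$. Hence
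\[
\EE\Delta_xf_k\ge\PP(\mathcal G)-O(\rho^{\alpha/2}).
\]

Fix $\rho$ to be a small enough constant. We have shown that
\[
\varphi(z_0,\dots,z_d,x)-\varphi(z_0,\dots,z_d,x')\gtrsim1\qquad\text{for }x\in I^-,\ x'\in I^+ .
\]
The configurations \eqref{eq:config} have $\nu^{d+1}$-measure $\gtrsim1$. So each term in \eqref{eq:hoef} is $\gtrsim1$, and $\Var W\gtrsim N$.

\paragraph{Conclusion.}
Theorem~\ref{th:stab} now gives $\Var W\asymp N$ and
\[
d_W(\widehat W,\calN(0,1))\lesssim N^{1/p-1/2}+N^{1-p/2}.
\]
By \eqref{eq:mean}, the theorem holds with $\gamma=1/2-1/p$. \qed

\subsection{Proof of theorem~\ref{th:iff}}

By \eqref{eq:mean}, it suffices to prove \eqref{eq:gap} with $N$ in place of $\bar f_n$.

\paragraph{Lower bound.}
Let $C(u)$ be the cap of mass $1$ with normal $u$. Its centroid depends continuously on $u$. So the sets $\{u:R_{C(u)}\cap R_{C_j}\ne\emptyset\}$, $j\le N$, are open, and by maximality they cover the unit sphere. The sphere is connected because $d\ge2$. Hence $C(u)$ can be joined to $C(-u)$ by at most $2N$ steps between caps whose cores meet.

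Write $y$ and $y'$ for the centroids of $C(u)$ and $C(-u)$. Applying Lemma~\ref{le:loc}(a) and \eqref{eq:tau} at each step, we find a constant $A$ such that
\[
\|y'-y\|_y\le A^N,\qquad\tau(y')\ge A^{-N}\tau(y).
\]
Let $\ell(z)=\tau(z)\,u\cdot(\pi z-\pi y)$, which extends to a linear form, and let $h=\max_{B_y}\ell=\ell(e)$ with $e\in B_y$. Then
\[
q_u(1/n)+q_{-u}(1/n)\le u\cdot(\pi y-\pi y')=\frac{|\ell(y')|}{\tau(y')}\le A^{2N}\frac h{\tau(y)} .
\]
On the set $y+\frac34e+\frac14B_y$ we have $\ell\ge h/2$ and $\tau\le2\tau(y)$. This set has mass at least a constant $c_3\in(0,1)$. By (F3),
\[
\frac h{4\tau(y)}\le q_u(c_3/n)-q_u(1/n)\lesssim q_u(1/n)-q_u(2/n).
\]
Since $u$ was arbitrary, $\delta_n\gtrsim A^{-2N}$. As $N\ge1$, this gives $\log(1/\delta_n)\lesssim N$.

\paragraph{Upper bound.}
Let $Q=\bigcap_u\{x:u\cdot x\le q_u(2/n)\}$. By the centerpoint theorem, $Q$ is a convex body for large $n$. If a closed halfspace is disjoint from $Q$, then by Helly's theorem it is disjoint from the intersection of $d$ of the constraints. It therefore has $\mu$-measure at most $2d/n$.

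Put $\delta=\delta_n\le1$ and $Q'=Q+\delta(Q-Q)$. By the definition of $\delta_n$, $h_{Q'}(u)\le q_u(1/n)$ for all $u$. So the cores $R_{C_j}$ project outside $Q'$, and
\[
N\lesssim n\,\mu(\RR^d\setminus Q').
\]
The boundary of $Q'$ is covered by $O(\delta^{-d})$ translates of $\frac\delta2(Q-Q)$ centered on it. Each translate is disjoint from $Q$, so it lies in a closed halfspace disjoint from $Q$. These halfspaces cover $\RR^d\setminus Q'$, because a segment from an outside point to $Q$ crosses $\partial Q'$. Hence $N\lesssim\delta^{-d}$.

\paragraph{The equivalences.}
By \eqref{eq:gap}, (iii) and (iv) are equivalent. Theorem~\ref{th:hull} shows that (iii) implies (ii), and (ii) implies (i).

Suppose that $\bar f_n$ is bounded along a subsequence. Then $f_k(P_n)$ is an integer with bounded variance, so it has an atom of mass bounded away from zero. The variable $n-V(P_n)$ is nonnegative, has bounded mean by \eqref{eq:mean}, and has variance $\gtrsim1$. Its standardization is therefore bounded below by a constant. Neither can be asymptotically normal, so (i) implies (iii). \qed

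\subsection{Proof of propositions~\ref{pr:lc}, \ref{pr:supp} and \ref{pr:zero}}

\begin{proof}[Proof of Proposition~\ref{pr:lc}]
By (F3),
\[
q_u(1/n)-q_u(2/n)\le\frac{\log2}{\log(n/4)}\bigl(q_u(2/n)-q_u(1/2)\bigr).
\]
The last bracket is at most $q_u(1/n)+q_{-u}(1/n)$. So $\delta_n\le\log2/\log(n/4)$. Apply Theorems~\ref{th:hull} and \ref{th:iff} with $\alpha=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:supp}]
The support is convex, so some $u\cdot x$ is bounded above on it. For this $u$, $q_u(t)$ has a finite limit as $t\to0$. The numerator in the definition of $\delta_n$ then tends to zero, while the denominator is positive and increasing. Hence $\delta_n\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:zero}]
Let $g_n(x)$ be proportional to $1+n^2(|x|-1)_+$ for $|x|\le\exp(n^{2d-1})$, and infinite elsewhere. Integration in polar coordinates shows that $\{1<|x|\le2d\}$ has probability $O(n^{-2})$, and that $\{|x|>2d\}$ has probability $(d+o(1))/n$.

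With probability tending to $e^{-d}$, all observations fall in the unit ball. They are then uniform in it, so $\bar f_n\to\infty$ by Proposition~\ref{pr:lc}.

With probability bounded away from zero, exactly $d+1$ observations fall outside the unit ball, their norms exceed $2d$, and their directions are close to the vertices of a regular simplex. Their hull then contains the unit ball, and $f_0(P_n)=d+1$.
\end{proof}

\end{document}
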